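# Explicit Upper Bound for the Mordell–Weil Rank of $J_1(q)$

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that the Jacobian of the modular curve $X_1(q)$ satisfies
$$\operatorname{rank} J_1(q)(\mathbf Q)\le \big(\tfrac92+o(1)\big)\dim J_1(q)$$
as $q\to\infty$ through the primes. The Birch and Swinnerton-Dyer conjecture is not assumed, nor is any other hypothesis. A congruence modulo $q$ carries the rational points into Selmer groups of forms of weight 3, whose critical $L$-values cannot vanish.

## 1 Introduction

Kowalski and Michel [KM] proved that the analytic rank of $J_0(q)$ is at most $6.5\dim J_0(q)$ for large primes $q$. With VanderKam [KMV] they later lowered the constant to $1.1891$. The goal was an inequality $\operatorname{rank}J(\mathbf Q)\le C\dim J$ for modular Jacobians, and these results give it only under the Birch and Swinnerton-Dyer conjecture.

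The known cases of that conjecture do not suffice. They concern factors of analytic rank at most one, and the non-vanishing theorems in prime level leave out a positive proportion of the forms (see [KMV], and [Zho] for $\Gamma_1(q)$ in odd weight). For the remaining forms, the analytic rank is not known to bound the algebraic one. The general bounds from descent [OT] are at least exponential in the dimension. Linear bounds are known in certain pro-$p$ towers [Ell], where the bad primes are fixed, but we know of none for modular Jacobians of growing prime level.

We prove such a bound for $J_1(q)$.

**Theorem 1** *As $q\to\infty$ through the primes,*
$$\operatorname{rank}J_1(q)(\mathbf Q)\le\big(\tfrac92+o(1)\big)\dim J_1(q).$$

For a newform $f$ of weight 2, let $A_f$ be its abelian variety and put $r(f)=\operatorname{rank}A_f(\mathbf Q)/\dim A_f$. The set $S_2(\Gamma_1(q))^*$ of newforms has $g=\dim J_1(q)\sim q^2/24$ elements. Since $J_1(q)$ is isogenous to the product of the $A_f$, one for each Galois orbit, Theorem 1 is a bound for an average rank.

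**Theorem 2** *As $q\to\infty$ through the primes,*
$$\sum_{f\in S_2(\Gamma_1(q))^*}r(f)\le\big(\tfrac92+o(1)\big)g .$$

The proof does not involve the zeros of $L(f,s)$. There is an Eisenstein series of weight 1 on $\Gamma_1(q)$ congruent to $1$ modulo $q$, so each $f$ is congruent to forms $h$ of weight 3. If $A_f$ has large rank, these forms have large Selmer groups. By Kato's Euler system, their critical values are then divisible by a large power of $q$. These values are not central, so none of them is zero. Their normalized product is controlled by a single lattice index, which is at most $q^{(2+o(1))g}$.

One expects the rank of $J_1(q)$ to be $o(g)$, and we do not prove this. Nor do we obtain a bound of the right order for the factor $J_0(q)$. The remark ending Section 2 explains why.

**Acknowledgments.** The transfer of rational points to the Selmer group of a congruent form is Mazur's idea of visibility [CM], [DSW]. The expression of $L$-values as a lattice index appears in [AS], and our use of it is modelled on Carlitz's bound for relative class numbers [Cz]. In its main case, Theorem 3 below is contained in a theorem of Kim [Kim, §1.3].

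**Conventions.** We fix $\overline{\mathbf Q}\subset\mathbf C$ and an embedding $\overline{\mathbf Q}\subset\overline{\mathbf Q}_p$, with valuation $v(p)=1$. We write $\omega$ for the Teichmüller character and for its reduction. The field $E$ is a large finite extension of $\mathbf Q_p$, with integers $\mathcal O$, uniformizer $\pi$ and residue field $\mathbf F$. "Irreducible" means absolutely irreducible.

For an $\mathcal O$-module $X$ we put $\lg X=v(\pi)\operatorname{length}X$, which is unchanged when $E$ is enlarged. Given finitely many polynomials over $E$, a *generic* point is a point with coordinates in $\mathcal O$ at which the valuation of each polynomial is the least valuation of its coefficients. Such points exist after an unramified extension of $E$.

The letter $C$ denotes an absolute constant, not always the same.

## 2 Assembling the constant

We run one argument in two settings.

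- **(I)** $p=q$, $\ \Gamma=\Gamma_1(q)$, $\ k=3$.
- **(II)** $p=5$, $\ q\equiv1\bmod 4$, $\ \Gamma\subset\Gamma_0(q)$ the kernel of the quadratic character $\chi_q$, $\ k=6$.

Setting (I) is the main one. Setting (II) only serves to discard the forms of character $\chi_q$.

In both settings, the spaces $S_2(\Gamma)$ and $S_k(\Gamma)$ have bases $S_2(\Gamma)^*$ and $S_k(\Gamma)^*$ of newforms of level $q$. For such a form $h=\sum a_h(n)e(nz)$, let $h^c$ be the form with complex conjugate coefficients.

Let $G_S$ be the Galois group of the maximal extension of $\mathbf Q$ unramified outside $p$, $q$ and $\infty$. Let $\rho_h$ be its representation over $E$ in which the arithmetic Frobenius $\mathrm{Fr}_\ell$ has trace $a_h(\ell)$, and let $\bar\rho_h$ be the semisimplified reduction. Put $V_h=\rho_h^\vee(1)$ and choose a stable lattice $T_h\subset V_h$.

### 2.1 Step 1: descent

Let $f$ have weight 2. Then $V_f\simeq\rho_{f^c}$ occurs in the Tate module of $A_f$, and Kummer theory gives $r(f)\le\dim H^1(G_S,V_f)$. Since $V_f$ is odd and irreducible, the global Euler characteristic formula yields
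$$r(f)\le 1+\dim H^2(G_S,V_f).\tag{1}$$

We call a newform $h$ of weight $2$ or $k$ *good* if

- in setting (I), the image of $\bar\rho_h$ contains a conjugate of $SL_2(\mathbf F_q)$;
- in setting (II), $\bar\rho_h$ is irreducible and $h$ has character $\chi_q$.

This depends only on $\bar\rho_h$, as does the integer
$$j(h)=\sum_{\ell\in\{p,q\}}\dim H^0(\mathbf Q_\ell,\bar\rho_h).$$

### 2.2 Step 2: raising the weight

For $h\in S_k(\Gamma)^*$ good, let
$$\mathrm{Sha}(h)=\ker\Big(H^2(G_S,T_h)\to\bigoplus_{\ell\in\{p,q\}}H^2(\mathbf Q_\ell,T_h)\Big).$$

**Proposition 1** *In both settings,*
$$\sum_{\substack{f\in S_2(\Gamma)^*\\ \text{good}}}\big(r(f)-1-j(f)\big)\le\sum_{\substack{h\in S_k(\Gamma)^*\\ \text{good}}}\lg\mathrm{Sha}(h).$$

The proof is in Section 3.1.

### 2.3 Step 3: the critical values

For $h\in S_k(\Gamma)^*$ and $x\in\mathbf Q$, let $\lambda_h(x)$ be the value at $s=k-1$ of the analytic continuation of
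$$\sum_{n\ge1}a_h(n)\cos(2\pi nx)\,n^{-s}.$$
As $k\ge3$, we have $\lambda_h(0)=L(h,k-1)\neq0$ by [JS]. The ratios $\lambda_h(x)/\lambda_h(0)$ lie in the field of coefficients of $h$, and we set
$$\nu(h)=-\min_{x\in\mathbf Z_{(p)}}v\big(\lambda_h(x)/\lambda_h(0)\big).$$
This number is finite (see Appendix B) and non-negative. It measures the power of $p$ in the algebraic part of $L(h,k-1)$, without a choice of period.

**Theorem 3** *If $h\in S_k(\Gamma)^*$ is good, then $\lg\mathrm{Sha}(h)\le\nu(h^c)$.*

**Theorem 4** *In both settings, as $q\to\infty$,*
$$\sum_{h\in S_k(\Gamma)^*}\nu(h)\le\Big(\frac{k-1}2+o(1)\Big)\frac{\log q}{\log p}\,\dim S_k(\Gamma).$$

These are proved in Appendices A and B. We have $\dim S_k(\Gamma)\sim2g$ in setting (I) and $\dim S_k(\Gamma)\ll q$ in setting (II). With Proposition 1, this gives
$$\sum_{f\text{ good}}\big(r(f)-1-j(f)\big)\le\begin{cases}(2+o(1))\,g&\text{in setting (I)},\\ C\,q\log q&\text{in setting (II)}.\end{cases}\tag{2}$$

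### 2.4 Step 4: forms with small image

We now work in setting (I). Let $f$ have weight 2 and character $\omega^a$, where $a$ is even and $0\le a\le q-3$. The semisimplification of $\bar\rho_f$ on the inertia group at $q$ is one of
$$1\oplus\omega^{a+1},\qquad \omega\oplus\omega^a,\qquad \omega_2^{a+1}\oplus\omega_2^{q(a+1)},\tag{3}$$
where $\omega_2$ is a fundamental character of level two. For $a\ne0$ this is [Sav, Cor. 6.15]. For $a=0$ it holds because $A_f$ has toric reduction.

Call $f$ *exceptional* if $\bar\rho_f$ is irreducible but $f$ is not good. Write $R=\operatorname{rank}J_1(q)(\mathbf Q)$.

**Proposition 2** *The sum of $r(f)-1$ over the forms with $\bar\rho_f$ reducible is at most $(1+o(1))g$.*

**Proposition 3** *The sum of $r(f)$ over the exceptional forms is $O(Rq^{-1/2}+q\log q)$.*

See Sections 3.2 and 3.3.

### 2.5 Step 5: the total

By (3) we have $j(f)\le1$, and equality forces the type $1\oplus\omega^{a+1}$. In that case $\bar\rho_{f^c}=\bar\rho_f\otimes\omega^{-a}$ has type $\omega^{-a}\oplus\omega$, so $j(f^c)=0$ unless $a=0$. Hence $\sum_fj(f)\le g/2+O(q)$.

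Combining this with (2) and Propositions 2 and 3, we find
$$R\le g+\tfrac12g+2g+g+o(g)+O(Rq^{-1/2}).$$
Theorems 1 and 2 follow.

**Remark.** The forms of weight 3 congruent to forms on $\Gamma_0(q)$ have character $\omega^{-1}$. They make up a proportion of about $2/q$ of the family, and this subset is not stable under Galois conjugation. Theorem 4 comes from the size of a rational integer, so it controls only Galois-stable sums. This is why the method needs all the characters at once.

## 3 The intermediate propositions

### 3.1 Proposition 1

For $w=2$ or $k$, let $S_w(\mathcal O)$ be the module of cusp forms on $\Gamma$ with Fourier coefficients in $\mathcal O$. It is stable under the Hecke and diamond operators. The $\mathcal O$-algebra $\mathbf T_w$ generated by all the $T_n$ is dual to $S_w(\mathcal O)$ under $(t,F)\mapsto a_{tF}(1)$ [DI, §12]. It is an order in a product of copies of $E$, one for each newform.

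In setting (II), let $G=E_4$. In setting (I), let
$$G=1-\frac2{B_{1,\omega^{-1}}}\sum_{n\ge1}\sum_{m\mid n}\omega^{-1}(m)\,e(nz),$$
the Eisenstein series of weight 1 and character $\omega^{-1}$. Here $qB_{1,\omega^{-1}}=\sum_{m<q}m\,\omega^{-1}(m)\equiv-1\bmod q$.

In both settings $G$ has weight $k-2$ and $G\equiv1\bmod p$. Moreover $\ell^{k-2}\langle\ell\rangle G\equiv G\bmod p$ for $\ell\nmid pq$. Multiplication by $G$ is therefore an injection $S_2(\mathcal O)/p\to S_k(\mathcal O)/p$, and the formula for $T_\ell$ on Fourier expansions shows that it commutes with the Hecke operators. By duality we obtain a surjection
$$\mathbf T_k\to\mathbf T_2/p,\qquad T_n\mapsto T_n.$$

Let $B'$ be a local factor of $\mathbf T_2$ whose newforms are good, and let $B$ be the local factor of $\mathbf T_k$ which maps onto $B'/p$. Distinct $B'$ give distinct $B$. So it suffices to prove the inequality for the forms $f$ of $B'$ and the forms $h$ of $B$. They all have the same residual representation, and hence the same value $j$.

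By [Car], the $T_h$ are the specializations of a free $B$-module $\mathcal T$ of rank two with an action of $G_S$. Likewise the $T_f$ come from a module $\mathcal T'$ over $B'$. A representation with irreducible reduction is determined by its trace, so $\mathcal T\otimes_BB'/p\simeq\mathcal T'/p$.

Put $M=H^2(G_S,\mathcal T)$ and $M'=H^2(G_S,\mathcal T')$. The group $G_S$ has $p$-cohomological dimension 2, so $H^2$ commutes with base change. Hence $M$ maps onto $M'/pM'$, and the specialization of $M$ at $h$ is $M_h=H^2(G_S,T_h)$.

Choose a presentation
$$B^b\xrightarrow{\ A\ }B^a\to M\to0,\qquad b\ge a>j.$$
By local duality, $M_h/\mathrm{Sha}(h)$ is generated by $j$ elements. Thus $\mathrm{Fitt}_j(M_h)\supset\mathrm{Fitt}_0(\mathrm{Sha}(h))$. In other words, some minor of size $a-j$ of the specialized matrix $A_h$ has valuation at most $\lg\mathrm{Sha}(h)$.

Take generic matrices $P$ and $Q$ over $\mathcal O$, of sizes $(a-j)\times a$ and $b\times(a-j)$. Then $P$ is surjective, and
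$$v(\det PA_hQ)\le\lg\mathrm{Sha}(h)\quad\text{for every }h.$$
As an $\mathcal O$-linear endomorphism of $B^{a-j}$, the matrix $PAQ$ has determinant $\prod_h\det PA_hQ$. Therefore
$$\lg\operatorname{coker}(PAQ)\le\sum_h\lg\mathrm{Sha}(h).$$

This cokernel maps onto $\operatorname{coker}(PA)$, which is the quotient of $M$ by a submodule with $j$ generators. So it maps onto $X/pX$, where $X$ is the quotient of $M'$ by a $B'$-submodule with $j$ generators. Finally, by (1),
$$\lg(X/pX)\ge\operatorname{rank}_{\mathcal O}X\ge\sum_f\big(\dim H^2(G_S,V_f)-j\big)\ge\sum_f\big(r(f)-1-j\big).\qquad\square$$

### 3.2 Proposition 2

We begin in either setting. Suppose that $\bar\rho_f=\psi_1\oplus\psi_2$. The $\psi_i$ have order prime to $p$ and are unramified outside $pq$. In setting (II) they are also at most quadratic on inertia at $q$. So they are characters of $\Delta=\mathrm{Gal}(K/\mathbf Q)$, where $K=\mathbf Q(\zeta_q)$ in setting (I) and $K=\mathbf Q(\zeta_5,\sqrt q)$ in setting (II).

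Put $c(\psi)=\dim\operatorname{Hom}_\Delta(\mathrm{Cl}_K,\mathbf F(\psi))$. Since $p\nmid|\Delta|$, Poitou–Tate duality and class field theory give
$$\dim H^2(G_S,\omega\psi^{-1})\le c(\psi)+\sum_{\ell\in\{p,q\}}\dim H^0(\mathbf Q_\ell,\psi)-\dim H^0(\mathbf Q,\psi).$$
In setting (I) the last two terms cancel, because $q$ is totally ramified in $K$. Also $\dim H^2(G_S,V_f)\le\dim H^2(G_S,T_f/\pi)$. So (1) yields
$$r(f)-1\le c(\psi_1)+c(\psi_2)+\begin{cases}0&\text{in setting (I)},\\4&\text{in setting (II)}.\end{cases}\tag{4}$$

Now take setting (I), and let $\chi$ be the character of $f$. By (3), the pair $\{\psi_1,\psi_2\}$ is $\{1,\chi\omega\}$ or $\{\omega,\chi\}$. Since $c(1)=c(\omega)=0$ [Was, Prop. 6.16], we get
$$r(f)-1\le c(\chi)+c(\chi\omega).$$
Each even $\chi$ is the character of $q/12+O(1)$ newforms. The sum to be estimated is therefore at most
$$\Big(\frac q{12}+O(1)\Big)\sum_\psi c(\psi)\le\Big(\frac q{12}+O(1)\Big)\frac{\log|\mathrm{Cl}_K|}{\log q}.$$

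By Minkowski's theorem, each ideal class contains an ideal of norm at most $q^{q/2}$. Hence $|\mathrm{Cl}_K|\le q^{(1+\delta)q/2}\zeta(1+\delta)^q$ for every $\delta>0$. Taking $\delta=1/\log q$, we see that the sum is at most $(1+o(1))q^2/24$. $\square$

### 3.3 Proposition 3

Let $R(\chi)$ be the sum of $r(f)$ over the newforms of weight 2 and character $\chi$. We first show that
$$R(\chi_q)\ll q\log q.\tag{5}$$
There are no such forms unless $q\equiv1\bmod4$, and then we use setting (II). A form of character $\chi_q$ is either good or residually reducible. The good forms contribute $O(q\log q)$ by (2), since $j\le4$. For the others, $r(f)\ll\log q$ by (4), because $\mathbf Q(\zeta_5,\sqrt q)$ has class number at most $q^C$. This proves (5).

Return to setting (I), and let $f$ be exceptional with character $\omega^a$. By Dickson's classification, the image of $\bar\rho_f$ has order prime to $q$, and its projective image is dihedral, $A_4$, $S_4$ or $A_5$. Inertia at $q$ thus has cyclic projective image, of order $m$ say.

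In the dihedral case, the cyclic subgroup of index two cuts out a quadratic field, which must ramify at $q$. A generator of inertia lies outside that subgroup, so $m=2$. In every case, then, $m\le5$.

The integer $m$ is the order of the ratio of the two characters in (3). This leaves $O(1)$ values of $a$, of the following kinds.

- For the first two types, $m(a\pm1)\equiv0\bmod(q-1)$. Then $\gcd(a,q-1)$ divides $m$.
- For the third type, $m(a+1)=i(q+1)$ with $0<i<m$, so $ma\equiv2i-m\bmod(q-1)$. Either $\gcd(a,q-1)\le3$, or $2i=m$ and $\omega^a=\chi_q$.

So the exceptional forms have $O(1)$ possible characters $\chi$, and each of these is either $\chi_q$ or of order at least $(q-1)/5$. In the second case $\chi$ has $\gg q^{1/2}$ Galois conjugates. They all have the same value of $R(\chi)$, since conjugate newforms have the same abelian variety. Hence $R(\chi)\ll Rq^{-1/2}$. Together with (5), this proves the proposition. $\square$

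## A Proof of Theorem 3

As in [Kim], we use the rigidity of Kolyvagin systems to avoid comparing integral structures at $p$. We give the argument because setting (II) needs a weaker hypothesis on the image. Write $T=T_h$, $V=V_h$ and $T^*=\operatorname{Hom}(T,\mu_{p^\infty})$.

### A.1 The hypotheses of Mazur and Rubin

The representation $T/\pi$ is irreducible and $p\ge5$. The other hypotheses on $T$ in [MR, §3.5] come from the next lemma.

**Lemma 1** *(a) Some $\tau$ fixing $\mu_{p^\infty}$ has $T/(\tau-1)T\simeq\mathcal O$.*

*(b) The group $\mathrm{Gal}(\mathbf Q(T,\mu_{p^\infty})/\mathbf Q)$ has trivial $H^1$ with coefficients in $T/\pi$ and in $T^*[\pi]$.*

*Proof.* For (b), it suffices to find an element $\sigma$ acting on each module as a scalar other than 1. The prime-to-$p$ part of $\sigma$ is then central, and Sah's lemma applies.

In setting (I), the image of Galois contains a conjugate of $SL_2(\mathbf Z_p)$ by [Man]. This group is perfect, so it lies in the image of the commutator subgroup, which fixes $\mu_{p^\infty}$. We take for $\tau$ an elementary matrix, and $\sigma=-1$.

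In setting (II), inertia at $q$ acts through $1\oplus\chi_q$. This provides $\tau$, with eigenvalues $1$ and $-1$. If the commutator subgroup of the residual image has even order, it contains $-1$, which provides $\sigma$.

Otherwise, by Dickson's classification, $\bar\rho_h$ is induced from a quadratic field $F$. As $\det\bar\rho_h=\omega\chi_q$ has order 4, there is $\sigma_0\in G_F$ with $s=\det\bar\rho_h(\sigma_0)\ne1$. For $\gamma\notin G_F$, the element $\sigma=\sigma_0\gamma\sigma_0\gamma^{-1}$ has $\bar\rho_h(\sigma)=s$ and $\omega(\sigma)=s^2$. It acts as $s$ on both modules. $\square$

Let $\mathcal F$ be the canonical Selmer structure [MR, Def. 3.2.1]. Its condition at $p$ is all of $H^1(\mathbf Q_p,T)$. The Frobenius eigenvalues of $h$ at $p$ have absolute value $p^{(k-1)/2}$, so $H^0(\mathbf Q_p,\rho_h)=0$ by [Sai]. Hence $H^2(\mathbf Q_p,T)$ is finite, and $\mathcal F$ has core rank one [MR, Thm. 5.2.15].

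Let $\mathcal P_i$ be the set of primes $\ell\nmid pq$ such that $\ell\equiv1\bmod\pi^i$ and $T/(\pi^i,\mathrm{Fr}_\ell-1)T\simeq\mathcal O/\pi^i$. We remove from it the primes at which $\mathrm{Fr}_\ell$ has a $p$-power root of unity as an eigenvalue.

In setting (II) no prime is removed, by Deligne's theorem. In setting (I) the removed set has density zero. Indeed only finitely many roots of unity can occur, and each is an eigenvalue on a closed null subset of every coset of $SL_2(\mathbf Z_p)$. The removal is harmless, because [MR] draws its auxiliary primes from sets of positive density (§3.6 there).

For $i\ge M$, Kolyvagin systems $\kappa=(\kappa_n)$ indexed by squarefree products of primes of $\mathcal P_i$ have the following properties.

- **(K1)** Those for $(T/\pi^M,\mathcal F)$ form a free $\mathcal O/\pi^M$-module of rank one, and a generator reduces to a non-zero system for $T/\pi$ [MR, Cor. 4.5.2].
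- **(K2)** Each of them has $\kappa_1\in\pi^{l}H^1_{\mathcal F}(\mathbf Q,T/\pi^M)$, where $l$ is the length of $H^1_{\mathcal F^*}(\mathbf Q,T^*)[\pi^M]$ [MR, Thm. 4.4.1 and Lemma 3.5.3].
- **(K3)** A Selmer structure of core rank zero on $T/\pi$ has no non-zero Kolyvagin system [MR, Thm. 4.2.2].

### A.2 Kato's classes

For $n$ squarefree and prime to $pq$, let $\mathbf Q(n)$ be the maximal $p$-extension of $\mathbf Q$ in $\mathbf Q(\zeta_n)$. Put $\mathcal O_n=\mathcal O_{\mathbf Q(n)}\otimes_{\mathbf Z}\mathcal O$. A basis of the line $\mathrm{Fil}^0D_{\rm dR}(V)$ turns the dual exponential into a map
$$\exp^*:H^1(\mathbf Q(n)\otimes\mathbf Q_p,V)\to\mathbf Q(n)\otimes E.$$

Since $\bar\rho_h$ is irreducible, there is an Euler system for $T$ whose classes $z_n\in H^1(\mathbf Q(n),T)$ satisfy
$$\sum_\sigma\psi(\sigma)\,\sigma(\exp^*z_n)=\Omega\,\frac{L^{(npq)}(h^c,\psi,k-1)}{L(h^c,k-1)}\tag{6}$$
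for all characters $\psi$ of $\mathrm{Gal}(\mathbf Q(n)/\mathbf Q)$. Here $\Omega\in E^\times$ is independent of $n$ and $\psi$, and the superscript indicates the omitted Euler factors. This is due to Kato [Kat, Thms. 6.6, 9.7, 12.5]; for this normalization see [Nak] and [Kim, §3]. We need no information about $v(\Omega)$.

By (6), $\exp^*z_1\neq0$. We may therefore choose the basis so that $\exp^*H^1(\mathbf Q_p,T)=\mathcal O$.

**Lemma 2** *There is $c$, independent of $n$, such that $\pi^c\exp^*H^1(\mathbf Q(n)\otimes\mathbf Q_p,T)\subset\mathcal O_n$.*

*Proof.* Let $W=V^\vee(1)$, and fix a lattice $\Lambda$ in $D_{\rm dR}(W)/\mathrm{Fil}^0$. The completions $K$ of $\mathbf Q(n)$ at $p$ are unramified, so $\mathcal O_K$ is self-dual for the trace form. By duality, it suffices to represent the classes in $\exp(\mathcal O_K\Lambda)$ by cocycles with values in a bounded subset of $W$ independent of $K$.

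For $m$ large and fixed, $\exp$ is given by the connecting map of the exact sequence of Banach representations of $G_{\mathbf Q_p}$
$$0\to W\to(\mathrm{Fil}^{-m}B_{\rm cris}^{\varphi=1})\otimes W\to(\mathrm{Fil}^{-m}B_{\rm dR}/B_{\rm dR}^+)\otimes W\to0 .$$
The set $\mathbf Z_p^{\rm nr}\Lambda$ is bounded in the last term. By the open mapping theorem, it lifts to a bounded set of elements $b$ of the middle term. Since $G_{\mathbf Q_p}$ is compact, the cocycles $\sigma\mapsto(\sigma-1)b$ are uniformly bounded. $\square$

Choose $u\in\mathcal O$ with $v(u)=\nu(h^c)$, and put
$$\theta_n=\mathrm{Tr}_{\mathbf Q(\zeta_n)/\mathbf Q(n)}\Big(\frac un\sum_{b\bmod n}\zeta_n^b\otimes\frac{\lambda_{h^c}(b/n)}{\lambda_{h^c}(0)}\Big).$$
By the definition of $\nu$, we have $\theta_n\in\mathcal O_n$. The characters $\psi$ have odd order, so they are even, and orthogonality of additive characters gives
$$\sum_\sigma\psi(\sigma)\,\sigma\theta_n=u\,\frac{L^{(n)}(h^c,\psi,k-1)}{L(h^c,k-1)}.\tag{7}$$

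Let $P_\ell(X)$ be the polynomial for which $P_\ell(\psi(\ell))^{-1}$ is the Euler factor at $\ell$ of $L(h^c,\psi,k-1)$. From (6) and (7) we get
$$\mathrm{Tr}_{\mathbf Q(n\ell)/\mathbf Q(n)}\theta_{n\ell}=P_\ell(\mathrm{Fr}_\ell^{-1})\theta_n,\qquad \exp^*z_n=\mu\,\theta_n,\tag{8}$$
where $\mu=\Omega u^{-1}\prod_{\ell\in\{p,q\}}P_\ell(\mathrm{Fr}_\ell^{-1})$.

Let $\mu(1)\in E^\times$ be the value of $\mu$ at the trivial character. Put $t=\operatorname{ord}_\pi\mu(1)$ and $w=\operatorname{ord}_\pi u$, so that
$$\operatorname{ord}_\pi(\exp^*z_1)=t+w.\tag{9}$$
Enlarge $c$ so that $\pi^c$ kills $H^2(\mathbf Q_p,T)$ and $\pi^c\mu$ has integral coefficients. Fix any $M>t+w$ and $i\ge M+2c$.

### A.3 The derivative classes

Let $n$ be a squarefree product of primes of $\mathcal P_i$. Let $D_n=\prod_{\ell\mid n}D_\ell$ be Kolyvagin's operator. Thus $(\gamma_\ell-1)D_\ell=[\mathbf Q(\ell):\mathbf Q]-\mathrm{Tr}$, where $\gamma_\ell$ generates $\mathrm{Gal}(\mathbf Q(\ell)/\mathbf Q)$.

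For $\ell\in\mathcal P_i$ we have $P_\ell(1)=\det(1-\ell^{-1}\mathrm{Fr}_\ell\mid T)\equiv0\bmod\pi^i$. The first relation in (8) then shows, by induction on $n$, that $D_n\theta_n$ is Galois invariant modulo $\pi^i\mathcal O_n$. The second relation gives
$$\exp^*(D_nz_n)\in\mu(1)D_n\theta_n+\pi^{i-c}\mathcal O_n\subset\pi^t\mathcal O_n.\tag{10}$$

Let $\kappa_n'\in H^1(\mathbf Q,T/\pi^i)$ be the class which restricts to $D_nz_n$. Since $\pi^c$ kills $H^2(\mathbf Q_p,T)$, the localization of $\kappa'_n$ at $p$, taken modulo $\pi^{i-c}$, lifts to some $y\in H^1(\mathbf Q_p,T)$. Over $\mathbf Q(n)\otimes\mathbf Q_p$, the classes $y$ and $D_nz_n$ differ by a multiple of $\pi^{i-c}$. By Lemma 2 and (10), we conclude that $\exp^*y\in\pi^t\mathcal O$.

By [MR, Thm. 3.2.4 and Appendix A], there is a Kolyvagin system $\kappa$ for $(T/\pi^M,\mathcal F)$ with $\kappa_1=z_1\bmod\pi^M$, in which each $\kappa_n$ is an $\mathcal O$-linear combination of the $\kappa'_d$ with $d\mid n$. (The Euler factors used in [MR] and [Kat] agree modulo $\ell-1$. Passing from one convention to the other [Rub, §9.6] changes neither $z_1$ nor the $\kappa_d'$.)

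The local condition at $p$ for $T/\pi^M$ is $H^1(\mathbf Q_p,T)/\pi^M$, and $\exp^*$ maps it onto $\mathcal O/\pi^M$. We have shown that
$$\operatorname{ord}_\pi(\exp^*\kappa_n)\ge t\quad\text{for all }n.\tag{11}$$

By (K1) we can write $\kappa=\pi^s\kappa^0$, with $\kappa^0$ a generator. We claim that $\exp^*\kappa_n^0$ is a unit for some $n$. Suppose not, and replace the condition at $p$ for $T/\pi$ by the kernel of $\exp^*\bmod\pi$. The reduction of $\kappa^0$ is then a non-zero Kolyvagin system for the new structure. The kernel has codimension one, so the new structure has core rank zero by the Greenberg–Wiles formula. This contradicts (K3).

It now follows from (11) that $s\ge t$. On the other hand, (K2) applied to $\kappa^0$, together with (9), gives $s+l\le t+w$. Hence $l\le w$.

This holds for all large $M$, so $H^1_{\mathcal F^*}(\mathbf Q,T^*)$ has length at most $w$. By Poitou–Tate duality, that group contains the Pontryagin dual of $\mathrm{Sha}(h)$. Thus $\lg\mathrm{Sha}(h)\le v(u)=\nu(h^c)$. $\square$

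## B Proof of Theorem 4

Let $d=\dim S_k(\Gamma)$, so that $d\asymp[SL_2(\mathbf Z):\Gamma]$. Identify the dual of $S_k(\Gamma)$ with the algebra $\mathbf C^d$ by evaluating at the newforms. The norm dual to the Petersson norm is
$$\|t\|^2=\sum_h\frac{|t_h|^2}{(h,h)},\qquad (h,h)=\int_{\Gamma\backslash\mathbf H}|h|^2y^{k-2}\,dx\,dy.$$
All covolumes in $\mathbf C^d$ refer to this norm.

The ring $\mathbf T$ generated over $\mathbf Z$ by the Hecke and diamond operators is a lattice in
$$\mathbf T_{\mathbf R}=\{t:t_{h^c}=\overline{t_h}\text{ for all }h\}.$$
The decomposition $\mathbf C^d=\mathbf T_{\mathbf R}\oplus i\mathbf T_{\mathbf R}$ is orthogonal. We write $\mathrm{Re}$ and $\mathrm{Im}$ for its two components.

Let $\mathcal V$ be the group of integer polynomials of degree at most $k-2$. For a path $\alpha$ and $P\in\mathcal V$, put
$$\operatorname{per}(\alpha\otimes P)=\Big(\frac{(-2\pi i)^{k-1}}{(k-2)!}\int_\alpha h(z)P(z)\,dz\Big)_h\in\mathbf C^d.$$
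Let $L$ be the image under $\mathrm{Re}\circ\operatorname{per}$ of the group of integral modular symbols, that is, of the combinations of such terms with $\alpha$ joining two cusps [Mer]. It is a $\mathbf T$-module. For $x=b/m$, the Mellin transform gives
$$\mathrm{Re}\operatorname{per}\big(\{x,\infty\}\otimes(mz-b)^{k-2}\big)=m^{k-2}\lambda(x),\qquad\lambda(x)=(\lambda_h(x))_h.\tag{12}$$

**Lemma 3** *The group $L$ is a lattice in $\mathbf T_{\mathbf R}$, of covolume at least $C^{-d}$.*

*Proof.* Let $\alpha$ be the arc of the unit circle from $i$ to $e^{i\pi/3}$. Its translates under $SL_2(\mathbf Z)$ form a tree onto which $\mathbf H$ retracts. Modulo $\Gamma$, the $1$-chains of this tree with coefficients in $\mathcal V$ form a lattice $\mathbf Z^N$ with $N\ll d$. A basis is given by the $\gamma(\alpha\otimes z^m)$, for $\gamma\in\pm\Gamma\backslash SL_2(\mathbf Z)$ and $0\le m\le k-2$.

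Let $Z\subset\mathbf Z^N$ consist of the chains whose boundary vanishes over $\mathbf Q$. By the Eichler–Shimura isomorphism [Shi, Ch. 8], $H=\operatorname{per}(Z)$ is a lattice in $\mathbf C^d$. The reflection $z\mapsto-\bar z$ preserves the tree and normalizes $\Gamma$. It follows that $H^+=\mathrm{Re}\,H$ and $H^-=\mathrm{Im}\,H$ are lattices in $\mathbf T_{\mathbf R}$, with $2H^+\oplus2iH^-\subset H$. Hence
$$\operatorname{covol}(H^+)\operatorname{covol}(H^-)\ge4^{-d}\operatorname{covol}(H).\tag{13}$$

*A lower bound for $H$.* The intersection number of two elements of $Z$ is rational, with bounded denominator. Under the Eichler–Shimura isomorphism and Poincaré duality, it equals a non-zero constant depending only on $k$, times the real part ($k$ odd) or the imaginary part ($k$ even) of the hermitian product of their periods. This bilinear form is non-degenerate on $\mathbf C^d$. Its Gram determinant on $H$ is thus at least $C^{-d}$ in absolute value, and so $\operatorname{covol}(H)\ge C^{-d}$.

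*An upper bound for $H^-$.* The lattice $Z$ is defined by linear equations at the vertices. Each equation involves at most three edges and has bounded integer coefficients. A primitive sublattice of $\mathbf Z^N$ has the same covolume as its orthogonal lattice, so Hadamard's inequality gives $\operatorname{covol}(Z)\le C^d$ for the standard norm.

For $F\in S_k(\Gamma)$, the mean value inequality on a fixed compact neighbourhood of $\alpha$ gives
$$\sum_{\gamma,m}\Big|\int_\alpha(F|_k\gamma)(z)\,z^m\,dz\Big|^2\ll(F,F).$$
Hence $\operatorname{per}$ has bounded operator norm on $\mathbf R^N$. The kernel of $Z\to H^-$ is a sublattice of $\mathbf Z^N$, so it has covolume at least 1. Therefore $\operatorname{covol}(H^-)\le C^d$. By (13), we get $\operatorname{covol}(H^+)\ge C^{-d}$.

*Passing from $H^+$ to $L$.* The boundary of a modular symbol lies in the group
$$\mathcal B=\bigoplus_{\text{cusps}}\mathcal V\big/\{P(z+w)-P(z):P\in\mathcal V\},$$
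where $w\in\{1,q\}$ is the width of the cusp. A symbol with zero boundary comes from $H_1(\Gamma,\mathcal V)$, so its period lies in $H$. Each summand of $\mathcal B$ has torsion of order $(k-2)!\,w^{k-2}$, and there are $O(d/q)$ cusps. Hence $|\mathcal B_{\rm tors}|\le C^d$.

The operator
$$\eta=(T_2-1-2^{k-1}\langle2\rangle)(T_2-\langle2\rangle-2^{k-1})$$
kills the Eisenstein series, and so it kills $\mathcal B\otimes\mathbf Q$. Thus $\eta L\cap H^+$ has index at most $C^d$ in $\eta L$. The coordinates of $\eta$ are bounded. They are non-zero, because the Frobenius eigenvalues at 2 of a cusp form have absolute value $2^{(k-1)/2}\ne1$.

It follows that $L$ is discrete. It has full rank, as it contains $\mathbf T\lambda(0)$ by (12) and no coordinate of $\lambda(0)$ is zero. Finally
$$\operatorname{covol}(L)\ge C^{-d}\operatorname{covol}(H^+),$$
which proves the lemma. $\square$

**Lemma 4** *For every $\varepsilon>0$ and $q$ large, the lattice $\mathbf T\lambda(0)$ has covolume at most $q^{((k-1)/2+\varepsilon)d}$.*

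*Proof.* The unit $1\in\mathbf C^d$ is the functional $F\mapsto a_F(1)$. Integrating over the strip $0\le x\le1$, $y\ge1$ gives $|a_F(1)|^2\ll(F,F)$, so $\|1\|\ll1$. The convexity bound gives $L(h,k-1)\ll q^{\varepsilon/3}$. Hence $\|\lambda(0)\|\ll q^{\varepsilon/3}$.

By the valence formula, a form on $\Gamma_0(q)$ with a given character is determined by its coefficients of index $n\le k(q+1)/12$. So the operators $T_n\langle b\rangle$, with $n$ in this range and $b\in(\mathbf Z/q\mathbf Z)^\times$, span $\mathbf T\otimes\mathbf Q$. By Deligne's bound, their coordinates are $\ll q^{(k-1)/2+\varepsilon/3}$. We conclude by applying Hadamard's inequality to $d$ independent vectors $T_n\langle b\rangle\lambda(0)$. $\square$

Put $\mathfrak a=\lambda(0)^{-1}L$. By Lemmas 3 and 4, this $\mathbf T$-module contains $\mathbf T$ with finite index, and
$$[\mathfrak a:\mathbf T]\le q^{((k-1)/2+o(1))d}.\tag{14}$$
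In particular $\mathfrak a\subset\mathbf T\otimes\mathbf Q$. By (12), the module $\mathfrak a\otimes\mathbf Z_{(p)}$ contains $\lambda(x)/\lambda(0)$ for every $x\in\mathbf Z_{(p)}$. This shows that $\nu(h)$ is well defined and finite. It also shows that a generic element $y$ of $\mathfrak a\otimes\mathcal O$ has $v(y_h)\le-\nu(h)$ for every $h$.

Multiplication by $y$ maps $\mathbf T\otimes\mathcal O$ into $\mathfrak a\otimes\mathcal O$, and has determinant $\prod_hy_h$. Therefore
$$\sum_h\nu(h)\le-v\Big(\prod_hy_h\Big)\le v\big([\mathfrak a:\mathbf T]\big)\le\frac{\log[\mathfrak a:\mathbf T]}{\log p}.$$
Theorem 4 now follows from (14). $\square$

# References

[AS] Agashe, A. and Stein, W.: Visible evidence for the Birch and Swinnerton-Dyer conjecture for modular abelian varieties of analytic rank zero, Math. Comp. 74 (2005).

[Car] Carayol, H.: Formes modulaires et représentations galoisiennes à valeurs dans un anneau local complet, Contemp. Math. 165 (1994).

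[CM] Cremona, J. and Mazur, B.: Visualizing elements in the Shafarevich–Tate group, Experiment. Math. 9 (2000).

[Cz] Carlitz, L.: A generalization of Maillet's determinant and a bound for the first factor of the class number, Proc. Amer. Math. Soc. 12 (1961).

[DI] Diamond, F. and Im, J.: Modular forms and modular curves, CMS Conf. Proc. 17 (1995).

[DSW] Dummigan, N., Stein, W. and Watkins, M.: Constructing elements in Shafarevich–Tate groups of modular motives, London Math. Soc. Lecture Notes 303 (2003).

[Ell] Ellenberg, J.: Upper bounds for the growth of Mordell–Weil ranks in pro-$p$ towers of Jacobians, arXiv:1001.4266.

[JS] Jacquet, H. and Shalika, J.: A non-vanishing theorem for zeta functions of $GL_n$, Invent. Math. 38 (1976).

[Kat] Kato, K.: $p$-adic Hodge theory and values of zeta functions of modular forms, Astérisque 295 (2004).

[Kim] Kim, C.-H.: The refined Tamagawa number conjectures for $GL_2$, with an appendix with R. Pollack, arXiv:2505.09121.

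[KM] Kowalski, E. and Michel, P.: Explicit upper bound for the rank of $J_0(q)$, arXiv:math/9810209.

[KMV] Kowalski, E., Michel, P. and VanderKam, J.: Non-vanishing of high derivatives of automorphic $L$-functions at the center of the critical strip, J. reine angew. Math. 526 (2000).

[Man] Manoharmayum, J.: A structure theorem for subgroups of $GL_n$ over complete local Noetherian rings with large residual image, Proc. Amer. Math. Soc. 143 (2015).

[Mer] Merel, L.: Universal Fourier expansions of modular forms, Lecture Notes in Math. 1585 (1994).

[MR] Mazur, B. and Rubin, K.: Kolyvagin systems, Mem. Amer. Math. Soc. 168, no. 799 (2004).

[Nak] Nakamura, K.: Zeta morphisms for rank two universal deformations, Invent. Math. 234 (2023).

[OT] Ooe, T. and Top, J.: On the Mordell–Weil rank of an abelian variety over a number field, J. Pure Appl. Algebra 58 (1989).

[Rub] Rubin, K.: Euler systems, Ann. of Math. Studies 147, Princeton University Press, 2000.

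[Sai] Saito, T.: Modular forms and $p$-adic Hodge theory, Invent. Math. 129 (1997).

[Sav] Savitt, D.: On a conjecture of Conrad, Diamond, and Taylor, Duke Math. J. 128 (2005).

[Shi] Shimura, G.: Introduction to the arithmetic theory of automorphic functions, Princeton University Press, 1971.

[Was] Washington, L.: Introduction to cyclotomic fields, 2nd edition, Springer, 1997.

[Zho] Zhou, Z.: Nonvanishing of the family of $\Gamma_1(q)$-automorphic $L$-functions at $s=1/2$, arXiv:2612.47831.
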